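\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\vep}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\Wed}{\mathrm{Wedge}}

\begin{document}

\title{Interfaces of multiplicity two in semilinear one-phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of the combustion equation $\Delta u=\frac12\beta(u)$, without assuming minimality, stability or finite Morse index. Audrito and Serra proved that entire solutions asymptotic to $(x_N)_+$ are one-dimensional. We treat the other one-dimensional limit, the wedge $\theta|x_N|$, near which the interface has multiplicity two and may have unbounded topology. In every dimension, an entire solution with linear growth and a wedge blow-down is symmetric about a hyperplane and monotone on each side of it. The same holds for classical solutions of Bernoulli's problem.

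In the plane no hypothesis at infinity is needed: every nonconstant solution is a monotone one-dimensional profile, or is radial, or is symmetric about a line and asymptotic to a unique wedge. We also prove that singular limits have a unique blow-up at every wedge point.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns arbitrary critical points of the flame propagation energy \cite{CV,CS}
\[
\EE_\vep(u,\Omega):=\int_\Omega|\nabla u|^2+\Phi_\vep(u)\,dx,\qquad \Phi_\vep(t):=\Phi(t/\vep),\qquad \Phi(t):=\int_0^t\beta .
\]
As in the work of Audrito and Serra \cite{AS}, $\beta\in C_c^\infty([0,\infty))$ is nonnegative, with $\beta(0)=0$, $\beta'(0)>0$ and $\int\beta=1$. We set $\vth:=\max\operatorname{supp}\beta$. Throughout the paper we also assume that, for some constant $C$,
\begin{equation}\label{H}
t\beta'(t)\le C\beta(t)\qquad\text{for all }t>0 .
\end{equation}
This forces $\beta>0$ in $(0,\vth)$. Conversely, \eqref{H} holds whenever $\beta$ is positive in $(0,\vth)$ and nonincreasing near $\vth$, as the usual combustion nonlinearities are.

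\subsection*{Critical points and the one-phase problem}
As $\vep\downarrow0$ one obtains Bernoulli's problem, which we include as the case $\vep=0$, with $\Phi_0:=\chi_{(0,\infty)}$.

\begin{defn}
For $\vep>0$, a \emph{critical point} of $\EE_\vep$ is a positive solution of $\Delta u=\frac12\Phi_\vep'(u)$. A \emph{critical point} of $\EE_0$ is a classical solution of
\[
u\ge0,\qquad \Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.
\]
That is, $u$ is continuous, $\{u>0\}$ lies locally on one side of its smooth boundary, and $u$ is $C^2$ up to that boundary.
\end{defn}

A \emph{blow-down} of an entire critical point is a locally uniform limit of $u(R_k\,\cdot)/R_k$ with $R_k\to\infty$.

\subsection*{Half-spaces and wedges}
There are two kinds of nonzero one-dimensional blow-downs: the half-space solution $(\nu\cdot x)_+$ and the wedges $\theta|\nu\cdot x|$. The first has multiplicity one and is the subject of \cite{AS}, where an improvement of flatness shows that critical points asymptotic to it are one-dimensional. This settled a conjecture of Fern\'andez-Real and Ros-Oton \cite{FR} on minimizers for $N\le4$. The argument extends to $N\le6$ by the classification of minimizing cones in \cite{OA}. See \cite{EFY,K} for monotone solutions and nondegenerate stable ones.

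Wedges do not occur for minimizers, but they cannot be avoided for critical points. They were identified in the singular limit by Weiss \cite{W}, and they can occur on a part of the limit free boundary of positive $\mathcal H^{N-1}$ measure. Kriventsov and Weiss \cite{KW} proved that this free boundary is rectifiable. One-dimensional symmetry fails near a wedge: for $\vep=0$ there are hairpins \cite{HHP}, catenoid-like solutions \cite{LWW} and periodic examples \cite{BSS,BK}.

The known rigidity results in this regime concern $\vep=0$ and use extra structure. They assume stability \cite{CFFS,FS,LoZ} or finite index \cite{FFS}, or they are planar and use complex analysis. In the plane, Traizet's correspondence \cite{T} leads to minimal surfaces of density two, which Bi \cite{Bi} has recently classified, using Alexandrov reflection among other tools. No such correspondence is known when $\vep>0$ or $N\ge3$.

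\subsection*{New results}
Our first result identifies the rigidity that survives in multiplicity two.

\begin{thm}\label{thm:main}
Let $N\ge2$, let $u$ be a critical point of $\EE_1$ or of $\EE_0$ in $\RR^N$, and let $\theta>0$, $\nu\in\mathbb S^{N-1}$.
\begin{enumerate}
\item[(a)] If some blow-down of $u$ is $\theta(\nu\cdot x)_+$, then $u$ is a nondecreasing function of $\nu\cdot x$.
\item[(b)] If some blow-down of $u$ is $\theta|\nu\cdot x|$, and $\liminf_{R\to\infty}R^{-1}\sup_{B_R}u>0$, then $u$ is even with respect to a hyperplane $\{\nu\cdot x=l\}$, and nondecreasing in the direction $\nu$ in $\{\nu\cdot x>l\}$.
\end{enumerate}
\end{thm}

The main statement is (b). It assumes no rate of convergence, no uniqueness of the blow-down, and no bound on the curvature or topology of the interface. Part (a) is a byproduct of the method. Under \eqref{H}, it is \cite[Theorem 1.4]{AS} without the hypothesis on level sets, and the proof is much shorter.

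In the plane we can describe all entire critical points.

\begin{thm}\label{thm:plane}
Let $u$ be a nonconstant critical point of $\EE_1$ in $\RR^2$. After a rigid motion, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $u(x)=v(x_2)$, where $v'=\sqrt{\Phi(v)}$.
\item[(b)] $u$ is radial, and $u=m\log|x|+c$ for large $|x|$, with $m>0$.
\item[(c)] $u$ is even in $x_2$, $\partial_2u>0$ in $\{x_2>0\}$, and $u=\theta|x_2|+o(|x|)$ for some $\theta\in(0,1]$. If $\theta<1$, then $u-\theta|x_2|$ is bounded, so the reaction zone $\{u\le\vth\}$ lies in a strip.
\end{enumerate}
\end{thm}

Thus every positive entire solution in the plane has an axis of symmetry, and every nonconstant one with sublinear growth is radial. All three alternatives occur, already among solutions of ordinary differential equations.

The estimate behind Theorem \ref{thm:main}(b) is local and uniform in $\vep$, so it also applies to limit interfaces.

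\begin{cor}\label{cor:limit}
Let $u_0$ be a locally uniform limit, in an open subset of $\RR^N$, of critical points of $\EE_{\vep_j}$ with $\vep_j\to0$. Let $\Sigma$ be the set of points at which some blow-up of $u_0$ is a nonzero wedge. Then the blow-up is unique at every point of $\Sigma$. Moreover, for each $\gamma\in(0,1)$, $\Sigma$ is contained in a countable union of $C^{1,\gamma}$ hypersurfaces.
\end{cor}

We do not know whether the growth assumption in Theorem \ref{thm:main}(b) is needed when $N\ge3$. In Theorem \ref{thm:plane}(c), we do not decide whether $u$ must be periodic in $x_1$ when $\theta<1$, or have a second axis of symmetry when $\theta=1$.

\section{Overview of the proofs and organization of the paper}

Flatness cannot be improved indefinitely near a wedge, because the interface may have holes or necks of any small size. We improve \emph{symmetry} instead. The holes produce no error term for this quantity, so we never need to describe them.

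Let $A\ge N$ be the constant of Lemma \ref{lem:spheres} and $c_0$ that of Lemma \ref{lem:planes}. Set $\eta:=1/(100A)$, and let $\sigma_P$ denote the reflection in a hyperplane $P$.

\begin{defn}
A critical point $u$ of $\EE_\vep$, $\vep\ge0$, satisfies $\Wed(\delta,r)$ if there are $\theta_r>0$ and $\nu_r\in\mathbb S^{N-1}$ such that
\[
\big|u-\theta_r|\nu_r\cdot x|\big|\le\delta\theta_rr\quad\text{in }B_{8r},\qquad \vep\le\delta\theta_rr .
\]
Fix such $\theta_r,\nu_r$. A hyperplane $\{e\cdot x=b\}$, $|e|=1$, is \emph{admissible} if $|e-\nu_r|+|b|/r\le c_0$. The \emph{asymmetry} of $u$ at scale $r$ is
\[
a(r):=\min_{P\ \mathrm{admissible}}\ \sup\Big\{\frac{|u(x)-u(\sigma_Px)|}{\theta_rr}\ :\ x\in B_{2r},\ |\nu_r\cdot x|\ge\frac{\eta r}4\Big\}.
\]
We write $P_r=\{e_r\cdot x=b_r\}$ for a minimizer. Note that $a(r)\le2\delta$.
\end{defn}

\begin{thm}\label{thm:decay}
Given $\gamma\in(0,1)$, there is $\delta_0=\delta_0(N,\beta,\gamma)>0$ with the following property. Let $0<r_0\le R$, and let $u$ be a critical point of $\EE_\vep$ in $B_{8R}$, $\vep\ge0$, satisfying $\Wed(\delta_0,r)$ for all $r\in[r_0,R]$. Then
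\[
a(r)\le(r/R)^\gamma\qquad\text{for all }r\in[r_0,R].
\]
\end{thm}

The slopes $\theta_r$ may be arbitrarily small. This is needed for Theorem \ref{thm:plane}.

The proof is by compactness, in the tradition of Savin \cite{Sa}, De Silva \cite{DS} and \cite{AS}. Iterating an improvement of symmetry is an idea familiar from Brendle and Choi \cite{BC}. We show that the normalized odd part of $u$ converges to a harmonic function in a half-space with zero Neumann data. The difficulty is to control this odd part near the interface. Moving planes would need information on the lateral boundary, where the interface is unknown. A large sphere bends away from the interface, so reflecting in it only needs information where $u$ is nearly linear.

Moving spheres are a classical variant of the method of Alexandrov and Serrin \cite{Se}; see \cite{LZ,McC}. Our equation is not conformally invariant. The key observation is that, since $\beta\ge0$, a suitable nonlinear Kelvin transform of $u$ is a subsolution inside the sphere.

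Section \ref{sec:spheres} contains this comparison argument. Section \ref{sec:blow} studies blow-downs. Theorem \ref{thm:decay} is proved in Section \ref{sec:imp}, and the results of the introduction in Section \ref{sec:proofs}. We write $x=(x',y)\in\RR^{N-1}\times\RR$ and $\bar x=(x',-y)$.

\section{Moving spheres and barriers}\label{sec:spheres}

In this section a \emph{solution} is a positive multiple of a critical point of some $\EE_\vep$, $\vep\ge0$. Given a center $X$, we write
\[
x^\rho:=X+\rho^2\frac{x-X}{|x-X|^2},\qquad m_x(\rho):=\Big(\frac{\rho}{|x-X|}\Big)^Au(x^\rho).
\]
With $d=|x-X|$ and $\omega=(x-X)/d$, we have $m_x(d)=u(x)$ and
\begin{equation}\label{mprime}
m_x'(\rho)=\Big(\frac\rho d\Big)^A\Big(\frac A\rho\,u(x^\rho)+\frac{2\rho}d\,\omega\cdot\nabla u(x^\rho)\Big).
\end{equation}

\begin{lem}\label{lem:spheres}
There is $A=A(N,\beta)\ge N$ with the following property. Let $D$ be closed, $X\notin D$ and $\rho_0>0$. Let $u$ be a solution near $\{x^\rho:x\in D,\ |x-X|\le\rho\le\rho_0\}$. Suppose that every $x\in\partial D$ with $d=|x-X|\le\rho_0$ satisfies
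\begin{equation}\label{bdry}
u(x)>0,\qquad m_x'(d)<0,\qquad m_x(\rho)<u(x)\quad\text{for }d<\rho\le\rho_0 .
\end{equation}
Then $u(x)\ge u(x^\rho)$ whenever $x\in D$ and $|x-X|\le\rho\le\rho_0$.
\end{lem}

\begin{proof}
\emph{Step 1: The transform.} Since $\beta(t)/t$ is smooth and positive near $0$, \eqref{H} gives $M>0$ with $(\log\beta)'\le1/t+M$ in $(0,\vth)$. Extend $Nte^{Mt}$ from $[0,\vth]$ to a smooth convex function $\psi_1$ with bounded derivative, and let $A:=\sup\psi_1'$.

If $\vep>0$, then $\Delta u=f(u)$ with $f(t)=c\beta(t/s)$ for some $c,s>0$. We put $\psi(t):=s\psi_1(t/s)$. Then $\psi$ is convex, $N\le\psi'\le A$, and $f/\psi$ is nonincreasing. If $\vep=0$, we normalize $|\nabla u|=1$ on the free boundary and put $\psi(t):=(N-2)t$.

Let $G_\ell$ be the flow defined by $\partial_\ell G_\ell=\psi(G_\ell)$, $G_0(t)=t$. In $\overline B_\rho(X)$ set
\[
\ell(x):=\log\frac\rho{|x-X|},\qquad u^\rho(x):=G_{\ell(x)}\big(u(x^\rho)\big),\qquad J:=2(X-x)\cdot\nabla u-\psi(u).
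\]
Then $u(x^\rho)\le u^\rho(x)\le m_x(\rho)$. On $\partial B_\rho(X)$ the function $u-u^\rho$ vanishes. Its inner normal derivative there, and its derivative in $\rho$, both equal $J/\rho$.

\smallskip
\emph{Step 2: The first bad radius.} Let $\Omega=\{u>0\}$. Consider pairs $(x,\rho)$ with $x\in D$, $|x-X|\le\rho\le\rho_0$ and $x^\rho\in\overline\Omega$. Call such a pair \emph{bad} if either $|x-X|<\rho$ and $u(x)\le u^\rho(x)$, or $|x-X|=\rho$ and $J(x)\le0$.

Bad pairs form a compact set. Indeed, if pairs of the first kind converge to a pair with $|x-X|=\rho$, we divide the inequality by $\rho-|x-X|$ and obtain $J\le0$ in the limit. When $\vep=0$, we do this after replacing $u$ by a local $C^2$ extension of $u|_{\overline\Omega}$ that is negative outside $\overline\Omega$.

It suffices to show that there are no bad pairs. Otherwise take one, $(x_0,\rho)$, with $\rho$ least, and write $B=B_\rho(X)$. By \eqref{bdry}, $x_0$ is interior to $D$, and $u>u^\rho$ on $\partial D\cap B$. By minimality and continuity,
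\begin{equation}\label{first}
u\ge u^\rho\quad\text{in }D\cap B,\qquad J>0\quad\text{in }D\cap B\cap\overline\Omega .
\end{equation}

\emph{Step 3: The case $\vep>0$.} Let $\Psi'=1/\psi$ and $U=\Psi(u)$. Then
\[
\Delta U+p(U)|\nabla U|^2=k(U),
\]
where $p(U)=\psi'(u)$ is nondecreasing and $k(U)=f(u)/\psi(u)\ge0$ is nonincreasing. By Kelvin's formula, $V(x):=U(x^\rho)$ satisfies
\[
\Delta V+2(N-2)\nabla\ell\cdot\nabla V+p(V)|\nabla V|^2=e^{4\ell}k(V).
\]
We have $U^\rho:=\Psi(u^\rho)=V+\ell$ and $\Delta\ell=-(N-2)|\nabla\ell|^2$. Therefore
\[
\Delta U^\rho+p(V)|\nabla U^\rho|^2=e^{4\ell}k(V)+\big(p(V)-N+2\big)\big(2\nabla\ell\cdot\nabla U^\rho-|\nabla\ell|^2\big).
\]
Since $\ell\ge0$, we have $p(V)\le p(U^\rho)$ and $e^{4\ell}k(V)\ge k(U^\rho)$. By \eqref{first},
\[
2\nabla\ell\cdot\nabla U-|\nabla\ell|^2=\frac J{\psi(u)|x-X|^2}\ge0 .
\]
Hence $w:=U-U^\rho\ge0$ satisfies $\Delta w\le C(|\nabla w|+w)$ in $\operatorname{int}D\cap B$.

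Since $X\notin D$, each component of this set has a boundary point in $\partial D\cap B$, where $w>0$. By the strong maximum principle, $w>0$ in $D\cap B$. By Hopf's lemma, $J>0$ on $\operatorname{int}D\cap\partial B$. So $(x_0,\rho)$ is not bad.

\smallskip
\emph{Step 4: The case $\vep=0$.} Now $u^\rho$ is the usual Kelvin transform. If $x\in\operatorname{int}D\cap B$ and $x^\rho\in\partial\Omega$, then $u^\rho$ has slope $e^{N\ell}>1$ at $x$, so \eqref{first} forces $u(x)>0$. Thus each component of $\{x\in\operatorname{int}D\cap B:x^\rho\in\Omega\}$ has a boundary point where $u>u^\rho$. On this set $u-u^\rho$ is harmonic and nonnegative. The strong maximum principle and Hopf's lemma give $x_0\in\partial B\cap\partial\Omega$, and $J>0$ on $\partial B\cap\Omega$ near $x_0$.

Let $n=(X-x_0)/\rho$ and $\nu=\nabla u(x_0)$, so that $J(x_0)=2\rho\,n\cdot\nu\le0$. If $n\cdot\nu<0$, then $u=0<u^\rho$ at $x_0+tn$ for small $t>0$, against \eqref{first}. If $n\cdot\nu=0$, then $n$ is tangent to $\partial\Omega$, so $D^2u(n,\nu)=0$ and $\partial_\nu J(x_0)=-N$. Since $\nu$ is tangent to $\partial B$ and points into $\Omega$, we get $J<0$ at nearby points of $\partial B\cap\Omega$. This is again a contradiction.
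\end{proof}

We now linearize this lemma around a wedge. Let $u_n$ be solutions, let $0<a_n\to0$, and set
\[
v_n(x):=\frac{u_n(x)-u_n(\bar x)}{a_n}.
\]
Assume there are $\gamma\in(0,1)$, $C_1\ge0$ and $\theta_{n,r}>0$, with $\theta_{n,1}=1$, such that for every fixed $L$ the following hold as $n\to\infty$, uniformly in $1\le r\le L/a_n$:
\begin{gather}
\frac{u_n(r\,\cdot)}{r\theta_{n,r}}\to|y|\quad\text{uniformly in }B_6\text{ and in }C^1_{\rm loc}(B_6\setminus\{y=0\}),\label{S1}\\
|v_n(x)|\le C_1\theta_{n,r}\,r^{1+\gamma}\quad\text{if }\max\{1,|x|\}=r\text{ and }y\ge\eta r/2 .\label{S2}
\end{gather}
By \eqref{S1}, $\theta_{n,r}\to1$ uniformly for bounded $r$.

\begin{lem}\label{lem:barrier}
Assume \eqref{S1}--\eqref{S2}. For $\kappa,h>0$, $t\in\RR$ and $z,z_0\in\RR^{N-1}$, set
\[
q(x'):=\kappa|x'-z|^2+2t,\qquad D:=\big\{y\le\max\{h,\eta|x'-z_0|\}\big\}.
\]
Suppose that, on each compact subset of $\partial D$, $v_n+q-(1+A)\kappa y^2$ is bounded below by a positive constant for large $n$. Then, for large $n$, the conclusion of Lemma \ref{lem:spheres} holds for $u_n$ with
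\[
\rho_0=\frac1{\kappa a_n},\qquad X=(z,\rho_0+a_nt).
\]
In particular, $v_n+q\ge-o(1)$ locally uniformly in $D\cap\{y>0\}$.
\end{lem}

\begin{proof}
We drop the index $n$. For $x\in D\cap\overline B_{\rho_0}(X)$, put $s=|x'-z|$, $\hat y=y-at$, $d=|x-X|$ and $x^*=x^{\rho_0}$. From $d^2=s^2+(\rho_0-\hat y)^2\le\rho_0^2$ and $y\le\eta s+C$ we get $s\le3\eta\rho_0$ and $y\le4\eta^2\rho_0$. A direct computation gives
\begin{equation}\label{inv}
(x^*)'-x'=\frac{\rho_0^2-d^2}{d^2}(x'-z),\qquad y+y^*=2at+\frac{\rho_0(s^2-\hat y^2)+\hat y(s^2+\hat y^2)}{d^2}.
\end{equation}
On compact subsets of $\{y>0\}$ we therefore have $x^*-\bar x=O(a)$ and $\rho_0/d=1+\kappa ay+o(a)$. By \eqref{S1}, on such sets
\begin{equation}\label{exp}
\begin{aligned}
u(x)-u(x^*)&=a\big(v+q-\kappa y^2+o(1)\big),\\
u(x)-m_x(\rho_0)&=a\big(v+q-(1+A)\kappa y^2+o(1)\big).
\end{aligned}
\end{equation}
So the last assertion follows from the first, and we only have to check \eqref{bdry}.

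Let $x\in\partial D\cap\overline B_{\rho_0}(X)$, $r=\max\{1,|x|\}$ and $\theta=\theta_{n,r}$. Then $cr\le y\le r$, with $c>0$ independent of $n$. As $\rho$ goes from $d$ to $\rho_0$, the point $x^\rho$ travels a distance at most $3y$, in a direction $\omega$ with $\omega_N\le-\frac12$. Also
\[
1\le(\rho/d)^A\le1+3Ay/\rho_0\le\tfrac{11}{10}.
\]
By \eqref{S1} and \eqref{mprime}, $m_x'<0$ while $y^\rho\ge y/2$, and $m_x'>0$ when $y^\rho\le-y/2$. In between, $m_x\le\frac{11}{10}\theta(y/2+o(y))<u(x)$. It remains to show that $m_x(\rho_0)<u(x)$ when $y^*\le-y/2$.

Suppose first that $s\ge S$, where $S$ is large and independent of $n$. Then $\eta r/2\le y\le2\eta s$ and $r\le2s$. By \eqref{inv}, $y+y^*\ge\frac34\kappa as^2$ and $|x^*-\bar x|\le3\kappa as^2$. Hence \eqref{S1} gives
\[
u(\bar x)-u(x^*)\ge\tfrac12\theta\kappa as^2,\qquad m_x(\rho_0)-u(x^*)\le15A\theta\kappa ay^2\le\tfrac14\theta\kappa as^2 .
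\]
Together with \eqref{S2}, this yields
\[
u(x)-m_x(\rho_0)\ge a\theta\big(\tfrac14\kappa s^2-C_1(2s)^{1+\gamma}\big)>0 .
\]
For $s\le S$, use \eqref{exp} and the hypothesis.
\end{proof}

\section{Blow-downs}\label{sec:blow}

We first recall some standard facts; see \cite[Chapter 1]{CS}, \cite{W} and \cite[Proposition 4.1, Lemma 5.5]{AS}. Their proofs use only the equation. Locally bounded families of critical points are locally uniformly Lipschitz, and entire critical points are globally Lipschitz.

Call $(u_0,\chi)$ a \emph{limit pair} if there are critical points $u_j$ of $\EE_{\vep_j}$, $0\le\vep_j\to0$, with $u_j\to u_0$ locally uniformly and $\Phi_{\vep_j}(u_j)\rightharpoonup\chi$ weakly-$*$. The $u_j$ are subharmonic, so they also converge in $H^1_{\rm loc}$. In $\{u_0>0\}$ we have $\Delta u_0=0$ and $\chi=1$. Moreover,
\begin{equation}\label{stat}
\Delta(u_0^2)=2|\nabla u_0|^2,\qquad \operatorname{div}\big((|\nabla u_0|^2+\chi)I-2\nabla u_0\otimes\nabla u_0\big)=0 .
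\end{equation}
The Weiss energy
\[
W(x_0,r):=r^{-N}\int_{B_r(x_0)}\big(|\nabla u_0|^2+\chi\big)-r^{-N-1}\int_{\partial B_r(x_0)}u_0^2
\]
is nondecreasing in $r$, and it is constant only if $u_0$ is $1$-homogeneous about $x_0$. The same monotonicity holds for critical points, with $\chi=\Phi_\vep(u)$. Consequently, blow-downs of entire critical points, and blow-ups of limit pairs at zeros of $u_0$, are limit pairs with $u_0$ $1$-homogeneous. For such a pair, $r^{-N}\int_{B_r}\chi$ equals the corresponding limit of $W$, for every $r$.

\begin{lem}\label{lem:cone}
If $(u_0,1)$ is a limit pair in $\RR^N$ and $u_0$ is $1$-homogeneous, then $u_0=\theta|\nu\cdot x|$ with $\theta\ge0$.
\end{lem}

\begin{proof}
If $u_0(x_0)=0$, then $W(x_0,0^+)=|B_1|=W(x_0,\infty)$, so $u_0$ is homogeneous about $x_0$. Hence $\{u_0=0\}$ is a linear subspace along which $u_0$ is invariant. If its codimension were at least $2$, then $u_0$ would be harmonic and nonnegative with $u_0(0)=0$, hence zero. So either $u_0\equiv0$, or $u_0$ is linear on each side of a hyperplane. The two slopes agree by \eqref{stat}.
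\end{proof}

In the plane we must also understand solutions whose blow-downs vanish.

\begin{prop}\label{prop:plane}
Let $u$ be a nonconstant critical point of $\EE_1$ in $\RR^2$ with no blow-down of the form $\theta(\nu\cdot x)_+$, $\theta>0$. Then $\chi\equiv1$ for every blow-down. Moreover, either $\{u\le\vth\}$ is compact, or $u$ satisfies $\Wed(\delta(R),R)$ for all large $R$, with $\delta(R)\to0$ and $\theta_R\ge R^{-1/4}$.
\end{prop}

\begin{proof}
Identify $\RR^2$ with $\mathbb C$. Since $u$ is not harmonic, we may assume $u(0)<\vth$. Set
\[
F:=1-\Phi,\qquad \mathcal Z:=\{u\le\vth\},\qquad \mu:=\Delta u,\qquad g:=u_x-iu_y ,
\]
and let $H(R)$ be the mean of $u^2$ on $\partial B_R$. As $u$ is subharmonic and nonconstant, $H$ increases to $\infty$.

For a disc $B$, the function $g_B:=g-\frac1{2\pi}\int_B\frac{d\mu(w)}{z-w}$ is holomorphic in $B$. For $\xi$ Lipschitz with compact support in $B$,
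\begin{equation}\label{pair}
\int F(u)\,\partial_z\xi=-\int g^2\,\partial_{\bar z}\xi=\int\xi g_B\,d\mu+\frac1{4\pi}\iint_{B\times B}\frac{\xi(z)-\xi(w)}{z-w}\,d\mu\,d\mu .
\end{equation}
The first equality is the equation in the form $\partial_{\bar z}(g^2)=-\partial_zF(u)$. The second follows from partial fractions and the Cauchy--Pompeiu formula, and holds for any locally bounded subharmonic function. This symmetrization is standard for vortices and critical measures; see \cite{MR}.

\smallskip
\emph{Step 1: $\chi\equiv1$.} For a blow-down $(u_0,\chi)$, each component of $\{u_0>0\}$ is a half-plane. By hypothesis, either $u_0>0$ a.e.\ and $\chi\equiv1$, or $u_0\equiv0$ and $\chi$ is constant by \eqref{stat}. Since $\mu(B_R)\le CR$, the functions $\Phi(u(R\,\cdot))$ are bounded in $BV_{\rm loc}$ and $\beta(u(R\,\cdot))\to0$ in $L^1_{\rm loc}$. So $\chi$ is $0$ or $1$. It equals $W(0,\infty)/\pi$, so it is the same for all blow-downs.

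If $\chi=0$, then $\{u>\vth\}$ has density zero at infinity. The mean value inequality gives $\sup_{B_R}(u-\vth)_+\le\frac14\sup_{B_{2R}}(u-\vth)_+$ for large $R$. This is impossible, because $u$ is unbounded and Lipschitz. Hence $\chi\equiv1$ and $W(0,R)\le\pi$.

\smallskip
\emph{Step 2: The potential is negligible.} We claim that
\begin{equation}\label{negl}
\int_{B_R}F(u)+u\beta(u)=o\big(H(2R)\big).
\end{equation}
Since $u$ is positive and subharmonic, Jensen's formula gives, for $z\in B_R$ and $r\le\frac14$,
\[
\mu(B_{3R/2})\le C\sqrt{H(2R)},\qquad \mu(B_{rR}(z))\le\frac{C\sqrt{H(2R)}}{\log(1/r)} .
\]
By \eqref{H}, $F\le C\beta$ on $[\vth/2,\infty)$. So it suffices to bound $|\{u<\vth/2\}\cap B_R|$.

Fix $r$, and cover $B_R$ with bounded overlap by discs $B^i$ of radius $rR$ centered in $B_R$. The function $(F(u)-F(3\vth/4))_+$ has gradient at most $C\beta(u)$. By Step 1, for large $R$ it vanishes on at least half of each $B^i$. The Sobolev--Poincar\'e inequality gives $|\{u<\vth/2\}\cap B^i|\le C\mu(B^i)^2$. The sum over $i$ is at most $CH(2R)/\log(1/r)$. Since $r$ is arbitrary, \eqref{negl} follows.

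\smallskip
\emph{Step 3: Normalized limits.} From $W\le\pi$ and \eqref{negl},
\[
RH'(R)=\frac1\pi\int_{B_R}|\nabla u|^2+\tfrac12u\beta(u)\le2H(R)+o\big(H(2R)\big).
\]
The function $R^{-5/2}H(R)$ tends to zero. By the last inequality, for large $R$ its maximum over $[R,\infty)$ cannot be interior. Hence $H(tR)\le t^{5/2}H(R)$ for $t\ge1$.

It follows that $\tilde u_R:=u(R\,\cdot)/\sqrt{H(R)}$ subconverges in $W^{1,1}_{\rm loc}$ to a subharmonic function $u_\infty$ with $0\le u_\infty\le C(1+|z|)^{5/4}$. The circular means $H(tR)/H(R)$ converge locally uniformly in $t>0$ to the means $H_\infty(t)$ of $u_\infty^2$.

Since $u_\infty\ge0$, the measure $\Delta u_\infty$ has no atoms. For smooth $\xi$, the kernel in \eqref{pair} is bounded and continuous off the diagonal. So the right side of \eqref{pair} passes to the limit whenever $\Delta u_\infty(\partial B)=0$. The left side tends to zero by \eqref{negl}. Thus $(\partial_zu_\infty)^2$ is entire. It is constant, because $\int_{B_t}|\nabla u_\infty|^2\le Ct^{5/2}$ for $t\ge1$. So $\nabla u_\infty=\pm p$ a.e.\ for a fixed vector $p$. Being subharmonic and nonnegative,
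\[
u_\infty=|p\cdot z-b|+c,\qquad c\ge0,\qquad H_\infty(1)=1 .
\]

\emph{Step 4: A dichotomy.} These profiles form a compact family, and $|p|$ is bounded below on those with $H_\infty(2)\ge2$. So there is $\Lambda\ge2$ such that $H_\infty(2)\ge2$ implies $H_\infty(2t)\ge3H_\infty(t)$ for $t\ge\Lambda$.

Let $Q(R)=H(2R)/H(R)$. By compactness, if $R$ is large and $Q(R)\ge2$, then $Q\ge2$ on $[\Lambda R,\Lambda^2R]$, and by iteration on $[\Lambda R,\infty)$. There are thus two cases.
\begin{enumerate}
\item[(I)] $Q\ge2$ for all large $R$. Then every limit vanishes at $0$, so it is $\sqrt2\,|\nu\cdot z|$, and $Q\to4$.
\item[(II)] $Q<2$ for all large $R$. Then every limit has $p=0$, so it is the constant $1$, and $Q\to1$.
\end{enumerate}

\emph{Step 5: Clearing out.} Let $R_n\to\infty$ and $\lambda_n>0$. Suppose that, near a point $z_0$, the functions $\tilde u_{R_n}$ converge to a positive profile, and $g_n:=\lambda_ng(R_n\,\cdot)$ converges in $L^1$ to a holomorphic function $g_\infty$ with $g_\infty(z_0)\ne0$. We claim that $\mathcal Z/R_n$ avoids a fixed neighborhood of $z_0$ for large $n$.

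After translating and rescaling, we may assume that $z_0=0$, that these properties hold near $\overline B_2$, and that $|g_\infty-\zeta|\le\frac18$ there, with $|\zeta|=1$. The measures $\mu_n=2\partial_{\bar z}g_n\ge0$ satisfy $\mu_n(B_2)\to0$.

Call a radius \emph{good} if its circle misses $\mathcal Z/R_n$. Convergence in $W^{1,1}$ gives uniform convergence on most circles. So, for large $n$, the good radii in $(1,2)$ have measure at least $\frac12$. Choose $2=s_0>s_1>\dots\ge1$ such that the good radii in $(s_{k+1},s_k)$ have measure $2^{-k-2}$. Let $m_k=\mu_n(B_{s_k})$, and let $g^k$ be the function $g_B$ associated with $g_n$ and $B=B_{s_k}$. In $B_{s_{k+1}}$,
\[
|g^k-\zeta|\le\tfrac14+C\sum_{i<k}2^im_i .
\]
Let $\varphi$ be a radial cutoff between $B_{s_{k+2}}$ and $B_{s_{k+1}}$, with $|\nabla\varphi|\le2^{k+3}$, whose derivative vanishes except at good radii. For $\xi=\varphi/\zeta$, the left side of \eqref{pair} is zero. Taking real parts, we obtain
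\[
m_{k+2}\le C2^km_k^2\qquad\text{as long as }|g^k-\zeta|\le\tfrac12 .
\]
For small $m_0$, induction gives $m_k\le4^{2-k}m_0$ for all $k$. Hence $\mu_n(B_1)=0$. Then $\tilde u_{R_n}$ is harmonic in $B_1$ and converges uniformly in $B_{1/2}$, which proves the claim.

\smallskip
\emph{Step 6: Case \textup{(I)}.} By Step 5, the convergence to $\sqrt2|\nu\cdot z|$ is locally uniform off the line $\{\nu\cdot z=0\}$. By positivity and the mean value inequality, it is locally uniform everywhere. This gives $\Wed(\delta(R),R)$ with $\theta_R=\sqrt{2H(R)}/R$. Since $Q\to4$, we have $\theta_R\ge R^{-1/4}$ for large $R$.

\smallskip
\emph{Step 7: Case \textup{(II)}.} Now $H(R)$ and $M(R):=\mu(B_R)$ are $O(R^\delta)$ for every $\delta>0$. Hence $g=\frac1{2\pi}\int_{\mathbb C}\frac{d\mu(w)}{z-w}$, because the difference is entire and the mean of its modulus over $B_R$ tends to zero.

Let $\rho_n$ maximize $R^{-1/n}M(R)$ on $[n,\infty)$, and put $R_n=n\rho_n$. Then
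\[
1\le M(tR_n)/M(\rho_n)\le(nt)^{1/n}\qquad\text{for }t\ge1/n .
\]
Therefore $R_ng(R_nz)/M(R_n)\to1/(2\pi z)$ in $L^1_{\rm loc}$. By Step 5,
\[
r_n:=\max\{|z|:z\in\mathcal Z\cap\overline B_{R_n}\}=o(R_n).
\]

Suppose that $\mathcal Z$ is unbounded, so that $r_n\to\infty$. Put $\mathcal Z_n=(\mathcal Z\cap B_{R_n})/r_n$. Let $\hat\mu_n$ be the probability measure on $\mathcal Z_n$ obtained from $\mu$ by scaling. Since $\tilde u_{r_n}\to1$ in $W^{1,1}_{\rm loc}$, the projections $E_1,E_2$ of $\mathcal Z_n$ on the two axes have measure tending to zero.

Let $\varphi_j(t)=\int_0^t(1-\chi_{E_j})$. Take $\xi=\varphi_1(x)+i\varphi_2(y)$ in $B_2$, cut off in $B_3\setminus B_2$. Apply \eqref{pair} to $r_n\xi(\cdot/r_n)$ with $B=B_{R_n}$. The left side vanishes, and $|g_B|\le CM(R_n)/R_n$ in $B_{3r_n}$. Thus
\[
\iint\operatorname{Re}\frac{\xi(z)-\xi(w)}{z-w}\,d\hat\mu_n\,d\hat\mu_n=O(r_n/R_n)\to0 .
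\]
The integrand is nonnegative, and tends to $1$ uniformly away from the diagonal. So, along a subsequence, $\hat\mu_n$ converges to a Dirac mass at some point $z_*$. Then $r_ng(r_nz)/M(R_n)\to1/(2\pi(z-z_*))$, and Step 5 shows that $\mathcal Z_n$ shrinks to $z_*$. But $\mathcal Z_n$ contains $0$ and a point of modulus $1$. Hence $\mathcal Z$ is compact.
\end{proof}

\section{Improvement of symmetry}\label{sec:imp}

We first check that two approximate planes of symmetry must be close.

\begin{lem}\label{lem:planes}
There are positive constants $c_0,\delta_1,C$, depending only on $N$ and $\vth$, with the following property. Let $u$ satisfy $\Wed(\delta_1,r)$, and let $P=\{e\cdot x=b\}$ and $P'=\{e'\cdot x=b'\}$ be admissible. If $|u\circ\sigma_P-u\circ\sigma_{P'}|\le\lambda\theta_rr$ in $B_{r/8}(r\nu_r)$, then $|e-e'|+|b-b'|/r\le C\lambda$.
\end{lem}

\begin{proof}
Normalize $r=\theta_r=1$. The function $u$ is harmonic in $B_{3/4}(-\nu_r)$, so $|\nabla u+\nu_r|\le C\delta_1$ in $B_{1/2}(-\nu_r)$. With $\ell(x)=(e-e')\cdot x-(b-b')$, we have
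\[
\sigma_{P'}x-\sigma_Px=2\ell(x)e+2(e'\cdot x-b')(e-e').
\]
Also $|(e-e')\cdot\nu_r|\le c_0|e-e'|$, because $e-e'\perp e+e'$. Hence
\[
|\ell|\le\lambda+C(c_0+\delta_1)\big(|e-e'|+|b-b'|\big)\quad\text{in }B_{1/8}(\nu_r).
\]
The supremum of $|\ell|$ on this ball controls $|e-e'|+|b-b'|$. The claim follows for small $c_0$ and $\delta_1$.
\end{proof}

Suppose that $\Wed(\delta,r)$ and $\Wed(\delta,r')$ hold, with $\delta$ small and $r\le r'\le2r$. Then $\theta_{r'}/\theta_r=1+O(\delta)$ and, after a choice of sign, $\nu_{r'}=\nu_r+O(\delta)$. Comparing $P_r$ with $\nu_r^\perp$, and then with $P_{r'}$, gives
\begin{equation}\label{planes}
|e_r-\nu_r|+\frac{|b_r|}r\le C\delta,\qquad |e_r-e_{r'}|+\frac{|b_r-b_{r'}|}r\le C\big(a(r)+a(r')\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Suppose there are counterexamples $u_n$, with radii $R_n$ and with $\delta_n\to0$ in place of $\delta_0$.

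\smallskip
\emph{Step 1: Choice of scale.} Choose $r_n$ at which $a(r)(R_n/r)^\gamma$ exceeds both $1$ and half of its supremum. Rescale, and multiply $u_n$ by a constant, so that $r_n=1$ and $\theta_1=1$. Then $a_n:=a(1)$ satisfies
\[
0<a_n\le2\delta_n,\qquad R_n\ge a_n^{-1/\gamma},\qquad a(r)\le2a_nr^\gamma\quad\text{for }1\le r\le R_n .
\]
Summing \eqref{planes} over dyadic scales,
\begin{equation}\label{drift}
|e_r-e_1|+|b_r-b_1|/r\le Ca_nr^\gamma .
\end{equation}
For $r\le L/a_n$ we have $r\le R_n$ when $n$ is large, and the right side of \eqref{drift} tends to zero.

Apply a rigid motion, moving the origin by $o(1)$, so that $P_1=\{y=0\}$. Then \eqref{S1} holds, because $u_n(r\,\cdot)$ is eventually harmonic on compact subsets of $B_6\setminus\{y=0\}$. For $x$ as in \eqref{S2}, we have
\[
|u_n(x)-u_n(\sigma_{P_r}x)|\le2a_n\theta_rr^{1+\gamma},\qquad |\sigma_{P_r}x-\bar x|\le Ca_nr^{1+\gamma}.
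\]
This gives \eqref{S2}. The functions $u_n(\bar x)$ satisfy the same assumptions, with $-v_n$ in place of $v_n$.

\smallskip
\emph{Step 2: Compactness.} Take $z=z_0=0$ and $h=1$ in Lemma \ref{lem:barrier}. The bound \eqref{S2} applies on and above $\partial D$. On $\partial D$,
\[
q-(1+A)\kappa y^2\ge\tfrac\kappa2|x'|^2+2t-(1+A)\kappa .
\]
So for every $\kappa>0$ the lemma applies to both $v_n$ and $-v_n$, if $t$ is large in terms of $\kappa$. Hence a subsequence of $v_n$ converges locally uniformly in $\{y>0\}$ to a harmonic function $v$, with
\begin{equation}\label{subq}
|v(x)|\le C_\kappa+\kappa|x|^2\qquad\text{for every }\kappa>0 .
\end{equation}
Applying the lemma again, for all $q$ and $D$ as in its statement,
\begin{equation}\label{limmp}
v+q-(1+A)\kappa y^2>0\ \text{ on }\partial D\quad\Longrightarrow\quad v+q\ge0\ \text{ in }D\cap\{y>0\}.
\end{equation}
The same holds for $-v$.

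\smallskip
\emph{Step 3: The Neumann condition.} Fix $r>0$. Let $\tilde v$ and $\zeta$ be the Poisson integrals in $B_r$ of $v(x',|y|)$ and $|y|^{-1/2}$. Both are even in $y$, and $\zeta\to+\infty$ at the equator. We claim that $v=\tilde v$ in $B_r^+=B_r\cap\{y>0\}$. By symmetry it suffices to prove $v\ge\tilde v$.

If this fails, then for small $\epsilon>0$ the harmonic function $v-\tilde v+\epsilon\zeta-\epsilon y$ has infimum $m<-\epsilon r$ in $B_r^+$. Its lower limits on $\partial B_r$ are at least $-\epsilon r$. So the infimum is approached at a point $x_0=(z_0,0)\in B_r$.

The function $\varphi=m+\tilde v-\epsilon\zeta$ is smooth and even in $y$. We have $v\ge\varphi+\epsilon y$ in $B_r^+$ and $\liminf_{x\to x_0}v=\varphi(x_0)$. Let $l(x')$ be the first order Taylor polynomial of $\varphi$ at $x_0$. By \eqref{subq}, for large $K$,
\[
v\ge l(x')+\epsilon y-K|x-x_0|^2\qquad\text{in }\{y>0\}.
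\]
Take $q=2K|x'-z_0|^2-l(x')-\epsilon h/2$, so that $\kappa=2K$. On $\partial D$ we have $y\ge h$ and $y^2\le h^2+\eta^2|x'-z_0|^2$. Therefore, for small $h$,
\[
v+q-(1+A)\kappa y^2\ge\tfrac12\epsilon h-(2A+3)Kh^2>0\qquad\text{on }\partial D .
\]
But $\liminf_{x\to x_0}(v+q)=-\epsilon h/2$, contradicting \eqref{limmp}.

\smallskip
\emph{Step 4: Conclusion.} The even extension of $v$ is harmonic in $\RR^N$. By \eqref{subq}, $v=2(p\cdot x'+b)$ for some $p$ and $b$. The hyperplane $P'=\{y+a_n(p\cdot x'+b)=0\}$ is admissible at scale $1$. On bounded sets,
\[
\sigma_{P'}x-\bar x=O(a_n),\qquad y+(\sigma_{P'}x)_N=-a_nv(x')+O(a_n^2).
\]
By \eqref{S1}, $u_n-u_n\circ\sigma_{P'}=o(a_n)$ locally uniformly in $\{y\ne0\}$. Thus $a_n=a(1)=o(a_n)$, a contradiction.
\end{proof}

\begin{cor}\label{cor:global}
Let $u$ be an entire critical point satisfying $\Wed(\delta(R),R)$ for all large $R$, with $\delta(R)\to0$. After a rigid motion, $\nu_R$ tends up to sign to the vertical direction, $u$ is even in $y$, and $u$ is nondecreasing in $y$ for $y>0$.
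\end{cor}

\begin{proof}
Letting $R\to\infty$ in Theorem \ref{thm:decay} gives $a(r)=0$ for all large $r$. By \eqref{planes}, $P_r$ does not depend on $r$, and $\nu_r$ tends to its normal. Take $P_r=\{y=0\}$.

The functions $u_n=u(n\,\cdot)/(n\theta_n)$ satisfy \eqref{S1}--\eqref{S2} with $a_n=n^{-2}$ and $C_1=0$. Apply Lemma \ref{lem:barrier} with $\kappa=h=1$, $z=z_0=0$ and $t=A$. In the original variables, the spheres have center $(0,n^3+A/n)$ and any radius up to $n^3$. Given $s>0$, choose the sphere through $(0,s)$ and let $n\to\infty$. We obtain
\[
u(x',y)\ge u(x',2s-y)\qquad\text{for }y>s>0 .
\]
This gives the monotonicity, and $u(x)\ge u(\bar x)$ for $y>0$. The opposite inequality follows by reversing $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}, Theorem \ref{thm:plane} and Corollary \ref{cor:limit}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
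(a) After a rotation, $u_k=u(R_k\,\cdot)/R_k\to\theta y_+$. Let $X$ be a unit vector with last coordinate $\tau>0$. Take $\rho_0=2$ and $D=\{y\le h\}$, with $h=\tau^2/(8A)$.

For $x\in\partial D\cap\overline B_2(X)$ we have $d\ge\tau/2$ and $\omega_N\le-\tau/4$. By \eqref{mprime}, the function $m_x$ associated with $\theta y_+$ has derivative at most $-\theta\tau/4$ until it vanishes. The convergence of $u_k$ is locally uniform, and $C^1_{\rm loc}$ in $\{y>0\}$. So $u_k$ satisfies \eqref{bdry} for large $k$.

By Lemma \ref{lem:spheres}, in a fixed neighborhood of $0$, $u_k$ is nonincreasing along rays from $X$. Scaling back and letting $k\to\infty$, we find that $u$ is nondecreasing in the direction $X$. Since $X$ is arbitrary in the upper hemisphere, $u$ depends only on $y$.

(b) The given blow-down has $\chi\equiv1$, so $W(0,\infty)=|B_1|$. Hence every blow-down has $\chi\equiv1$. By Lemma \ref{lem:cone} and the growth assumption, all blow-downs are wedges with slopes bounded below. So Corollary \ref{cor:global} applies. The normal of the plane of symmetry is the limit of $\pm\nu_R$, which is $\pm\nu$.
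\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
If some blow-down is $\theta(\nu\cdot x)_+$ with $\theta>0$, then $u$ is one-dimensional and monotone by Theorem \ref{thm:main}. Its infimum is a zero of $\beta$ below $\vth$, hence $0$. Integrating the equation gives (a). Otherwise Proposition \ref{prop:plane} applies.

\smallskip
\emph{Step 1: Compact reaction zone.} In this case $u$ is positive, unbounded, and harmonic outside a disc. After a translation, $u=m\log|x|+c+O(|x|^{-2})$ with $m>0$, and the remainder has gradient $O(|x|^{-3})$. We use the classical moving plane argument.

Fix a unit vector $e$ and $t_0>0$, and let $\sigma_t$ be the reflection in $\{e\cdot x=t\}$. For large $L$ there is $c_L>0$ such that
\[
u(x)-u(\sigma_tx)\ge c_L(e\cdot x-t)\qquad\text{if }|x|=L,\quad t_0\le t\le e\cdot x .
\]
Indeed, when $|\sigma_tx|\ge L/2$, the logarithm contributes at least $2mt(e\cdot x-t)/L^2$ and the remainder at most $C(e\cdot x-t)/L^3$. When $|\sigma_tx|\le L/2$, use the maximum principle in $B_{L/2}$.

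So Lemma \ref{lem:spheres} applies with $D=\overline B_L$, $X=\Lambda e$ and $\rho_0=\Lambda-2t_0$, for large $\Lambda$. Let $\Lambda\to\infty$, then $L\to\infty$, then $t_0\to0$. We get $u\ge u\circ\sigma_0$ in $\{e\cdot x>0\}$ for every $e$, and (b) follows.

\smallskip
In the remaining case, Corollary \ref{cor:global} applies. Write $(x,y)$ for the coordinates. Then $u$ is even in $y$, and $u_y>0$ for $y>0$ by the strong maximum principle.

\smallskip
\emph{Step 2: Modica's inequality.} We recall the proof from \cite{Mo} that $P:=|\nabla u|^2-\Phi(u)\le0$. In $\{u>\vth\}$, $P$ is bounded and subharmonic. As we are in the plane, $\sup P$ is therefore approached in $\{u\le\vth\}$. So it is attained for a nonnegative limit of translates of $u$. For this limit,
\[
|\nabla u|^2\Delta P\ge\beta(u)\nabla u\cdot\nabla P .
\]
If $\sup P>0$, the strong maximum principle makes $P$ constant. Then $|\nabla u|$ is bounded away from zero, which is impossible for a nonnegative function. In particular $|\nabla u|\le1$.

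\smallskip
\emph{Step 3: The slope.} By the equation, there is a Lipschitz function $Y$, vanishing on $\{y=0\}$, with
\[
Y_x=u_xu_y,\qquad Y_y=\tfrac12\big(\Phi(u)+u_y^2-u_x^2\big),\qquad \Delta Y=\beta(u)u_y .
\]
This is the potential behind the Hamiltonian identities of \cite{G}. We work in $\{y>0\}$ from now on. Let $s=\sup Y/y$ and $V=sy-Y$. Then $V$ is nonnegative and superharmonic, and $\inf V/y=0$.

We have $V(z)=o(|z|)$. Otherwise $V\ge c|z_n|$ on discs $B_{c|z_n|}(z_n)\subset\{y>0\}$ with $z_n\to\infty$. Comparison with the harmonic measures of these discs would give $V\ge c'y$ everywhere.

Every blow-down of $u$ is $\theta|y|$ for some $\theta\in[0,1]$, with $\chi\equiv1$. The corresponding blow-down of $Y$ is $\frac12(1+\theta^2)y$. Hence $\theta^2=2s-1$, and the blow-down is unique. With $F=1-\Phi$,
\begin{equation}\label{gradV}
V_x=-u_xu_y,\qquad V_y=\tfrac12\big(F(u)+\theta^2+u_x^2-u_y^2\big).
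\end{equation}
If $\theta=0$, then $\Wed(\delta(R),R)$ gives $V_y(0,R)=-(\frac12+o(1))\theta_R^2\le-\frac14R^{-1/2}$ for large $R$. This contradicts $V\ge0$. So $\theta\in(0,1]$. From now on assume $\theta<1$.

\smallskip
\emph{Step 4: A lower bound.} We claim that $Z:=u-\theta y+V$ is bounded below. By \eqref{gradV},
\[
Z_y=\tfrac12\big(F(u)+u_x^2+(1-\theta)^2-(1-u_y)^2\big).
\]
Consider a limit $\bar u$ of translates $u(z_n+\cdot)$, where $u(z_n)\le\vth$ and $y_n\to\infty$. By Harnack's inequality, $u_y(z_n+\cdot)/u_y(z_n)$ subconverges to a positive solution $\phi$ of the linearized equation at $\bar u$.

The Liouville theorem of \cite{BCN} states that $w$ is constant if $\operatorname{div}(\phi^2\nabla w)=0$ in $\RR^2$ and $\phi w$ is bounded. So each derivative of $\bar u$ is a constant multiple of $\phi$. Hence $\bar u$ is $\vth$, or $0$, or a monotone one-dimensional profile. In the first case $Z_y(z_n)\to\frac12((1-\theta)^2-1)<0$. In the other two, $F(\bar u)=1-|\nabla\bar u|^2$, so
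\[
Z_y(z_n)\to\tfrac12(1-\theta)^2+\bar u_y(0)\big(1-\bar u_y(0)\big)>0 .
\]
Therefore $|Z_y|\ge c>0$ in $\{u\le\vth,\ y\ge M\}$ for some $M$.

For $0<\epsilon<c/2$, consider $Z+\epsilon\big(2y+(x^2-y^2)/R\big)$ in $B_R\cap\{y>M\}$. It is harmonic where $u>\vth$ and has no critical point where $u\le\vth$. So its minimum is attained on the boundary. It is at least $-M$ on $\{y=M\}$. On the arc it is at least $\epsilon R-o(R)$. Letting $R\to\infty$ and then $\epsilon\to0$ gives $Z\ge-M$ for $y\ge M$. For $y\le M$ this bound is immediate.

\smallskip
\emph{Step 5: Boundedness.} Set
\[
f:=\theta(u-\theta y)+V+M+1=\theta Z+(1-\theta)V+M+1\ge(1-\theta)V+1 .
\]
Where $u>\vth$, \eqref{gradV} and $u_y>0$ give
\[
|\nabla f|=\tfrac12|\nabla u-(0,\theta)|^2,\qquad |\nabla V|\ge\tfrac\theta2|\nabla u-(0,\theta)| .
\]
We claim that $|\nabla f|\le Cf^2/y^2$ at every point $z=(x,y)$. Fix a small $\epsilon_0>0$. If $f(z)\ge\epsilon_0y$, the claim holds because $f$ is Lipschitz.

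Otherwise $y>1/\epsilon_0$ and $V(z)\le C\epsilon_0y$. Since $V$ is nonnegative, superharmonic and Lipschitz, $V\le C\epsilon_0^{1/3}y$ in $B_{y/2}(z)$. By Step 4, $u\ge\theta y/2-V-M>\vth$ in this disc. So $V$ is harmonic there, and $|\nabla V(z)|\le4V(z)/y$. The claim follows.

Thus $|\nabla(1/f)|\le C/y^2$, and so $|1/f-l|\le C/y$ for a constant $l\ge0$. Since $f(0,y)=o(y)$, we have $l>0$. Hence $f$, $V$ and $u-\theta y$ are bounded in $\{y\ge2C/l\}$. As $u$ is Lipschitz and even, $u-\theta|y|$ is bounded in $\RR^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Pass to a subsequence to obtain a limit pair $(u_0,\chi)$, and suppose $0\in\Sigma$. Then $W(0,0^+)=|B_1|$. By Lemma \ref{lem:cone}, all blow-ups at $0$ are wedges. By \eqref{stat},
\[
\frac d{dr}\Big(r^{-N-1}\int_{\partial B_r}u_0^2\Big)=\frac2r\Big(W(0,r)-r^{-N}\int_{B_r}\chi\Big)\ge0 ,
\]
so they all have the same slope $\theta>0$.

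Fix a small $\delta\le\delta_0/2$. There is $R>0$ such that $u_0$ satisfies $\Wed(\delta,r)$, with $\vep=0$ and $\theta_r=\theta$, for all $r\le R$. For any $r_0>0$ and large $j$, Theorem \ref{thm:decay} applies to the approximating critical points on $[r_0,R]$. Passing to the limit, $a(r)\le(r/R)^\gamma$ for $u_0$ and all $r\le R$.

Lemma \ref{lem:planes} and \eqref{planes} also hold for $u_0$, since it is harmonic where it is positive. Summing over dyadic scales, we find a unit vector $\nu(0)$ with
\begin{equation}\label{rate}
|e_r-\nu(0)|+|b_r|/r\le C(r/R)^\gamma .
\end{equation}
Every blow-up is then even with respect to $\nu(0)^\perp$, and its normal is within $C\delta$ of $\pm\nu(0)$. So it equals $\theta|\nu(0)\cdot x|$.

Finally, let $\Sigma_m$ be the set of points of $\Sigma$ at which one can take $R=1/m$. Given nearby points $x,z\in\Sigma_m$, set $r=|x-z|/\delta$. The approximating wedges at $x$ and $z$ at scale $r$ agree up to a relative error $C\delta$. So Lemma \ref{lem:planes} applies to the two planes $P_r$. Together with \eqref{rate}, and after a choice of sign, it gives
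\[
|\nu(x)-\nu(z)|\le C_m|x-z|^\gamma,\qquad |\nu(x)\cdot(z-x)|\le C_m|x-z|^{1+\gamma}.
\]
By Whitney's extension theorem, $\Sigma_m$ is locally contained in a $C^{1,\gamma}$ hypersurface. Since $\Sigma=\bigcup_m\Sigma_m$, the proof is complete.
\end{proof}

\end{document}
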